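\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}
\DeclareMathOperator{\Ai}{Ai}
\DeclareMathOperator{\Bi}{Bi}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{\mathrm d}
\newcommand{\la}{\lambda}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}

\title{Darboux transformations and algebraic solutions of the\\ Jimbo--Miwa--Ueno equations in any rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the irreducible algebraic solutions of the Jimbo--Miwa--Ueno isomonodromy equations, for matrices of any size, when the Poincar\'e ranks of the poles add up to at least three. Every such solution is a Darboux transform of an exponential function on a rational curve, or of one of three $2\times2$ seeds built from the Airy function. Two of the Airy seeds give rise to the Yablonskii--Vorob'ev and Ohyama polynomials, and no further exceptional seeds appear in higher rank. If some pole has Poincar\'e rank at least two, we also show that every reducible algebraic solution is a direct sum of irreducible ones.
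\end{abstract}

\section{Introduction}

A Darboux transformation \cite{darboux} converts the solutions of one linear differential equation into those of another. Its usefulness for nonlinear problems comes from iteration. When the linear equation is part of a Lax pair, a single explicit seed solution generates an infinite family, whose members can be written as determinants \cite{crum,am}.

The algebraic solutions of the Painlev\'e equations are a well-known instance. The rational solutions of Painlev\'e II are governed by the Yablonskii--Vorob'ev polynomials, which are Wronskians \cite{am,ko}. Those of Painlev\'e III ($D_7$) are rational in $z^{1/3}$, and are governed by the Ohyama polynomials \cite{okso}. Harrow and Hone \cite{hh} recently expressed the latter as Wronskians too, by applying confluent Darboux transformations to the seed wave function
\begin{equation}\label{hhseed}
\mu^{-1/6}\zeta^{1/2}\Ai\Big(\big(9/\mu^2\big)^{1/3}\big(\tfrac14+\mu\zeta^2\big)\Big),\qquad \zeta=(z/2)^{1/3},
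\end{equation}
where $\mu$ is the spectral parameter (see also \cite{bm}). The seed for Painlev\'e II, in the Lax pair of Jimbo and Miwa, is again an Airy function \cite{ms}. Constructions of this kind raise an obvious question: what are all the seeds?

The natural setting for this question is the system of isomonodromy equations of Jimbo, Miwa and Ueno (JMU) \cite{jmu}, attached to an $n\times n$ linear system with any number of poles. Much is known when $n=2$. The algebraic solutions of Painlev\'e VI were classified by Lisovyy and Tykhyy \cite{lt}. In the presence of an irregular pole, the $2\times 2$ equations are the irregular Garnier systems, for which Diarra and Loray proved the following.

\begin{theorem}[\cite{dl}]\label{dlthm}
An algebraic solution of an irregular Garnier system either comes from a linear system with diagonal or dihedral differential Galois group, or is obtained by pulling back a fixed equation along a family of ramified covers. Up to isomorphism, among the systems with at least two independent variables there are exactly three algebraic solutions that are not of the first kind.
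\end{theorem}

This rests on a structure theorem of Loray, Pereira and Touzet \cite{lpt}, extending work of Corlette and Simpson \cite{cs}, which is specific to rank two. In higher rank, irregular connections need not be pulled back from curves. There are results for particular systems with one independent variable, such as the $A_{2k}$ Painlev\'e systems \cite{ggm}, but we know of no general classification.

Here we give one for every $n$, under the assumption that the sum $R$ of the Poincar\'e ranks is at least three. The number of regular singular points is arbitrary. Our main result, Theorem \ref{main}, says that an irreducible algebraic solution has an exponential seed, unless $n=2$ and $R=3$, in which case it may have an Airy seed. The two examples above therefore belong to the only exceptional families that exist.

The proof uses the harmonic metric on the total space of the deformation, whose existence is due to Mochizuki \cite{mochi}. Harmonic metrics have been applied to algebraic isomonodromic deformations with regular singularities in \cite{cs,ll}. In our case the metric provides a spectral curve, which moves according to equations of Whitham type \cite{krichever}. The new step is to find straight lines in the space of times along which this curve stands still, and to show that the spectral projectors are bounded along them. Liouville's theorem then forces the projectors to be horizontal.

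The next section fixes notation. In section \ref{seeds} we describe the seeds and state the main theorem. The spectral curve is constructed in section \ref{spectral}, and the theorem is proved in section \ref{proof}. Reducible systems are treated in section \ref{reducible}, which is followed by some conclusions. The remaining $2\times2$ case, where we follow the method of \cite{dl}, is placed in an appendix.

\section{Isomonodromy and Darboux transformations}

Let $S\subset\PP^1$ be finite and put $U=\PP^1\setminus S$. We consider $n\times n$ systems
\begin{equation}\label{system}
\partial_\la\Psi=A(\la)\Psi,
\end{equation}
where $A$ is rational with no poles in $U$. The points $a_1=\infty,a_2,\ldots,a_N$ of $S$ are irregular, and the others are at worst regular singular. As in \cite{jmu}, we assume that in the local parameter $x=\la-a_\nu$ (or $x=1/\la$ when $\nu=1$) there is a formal solution
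\begin{equation}\label{formal}
\Psi=F(x)\,x^{\Theta}\exp\diag(q_{\nu,1},\ldots,q_{\nu,n}).
\end{equation}
Here $F$ is an invertible matrix of formal Laurent series and $\Theta$ is constant and diagonal. The \emph{exponents} $q_{\nu,j}$ are polynomials in $1/x$ without constant term, of degree at most $r_\nu\geq1$, whose coefficients of $x^{-r_\nu}$ are pairwise distinct. The integer $r_\nu$ is the Poincar\'e rank, and we set
$$R=r_1+\cdots+r_N.$$
The coefficients of the exponents are the \emph{times}. They form a vector space $\cQ$ of dimension $nR$, in which the condition on the leading coefficients defines an open set $\cT$. The positions of the poles can be varied as well, but we keep them fixed. This only weakens the hypothesis of our theorem.

By a \emph{Darboux transformation} of (\ref{system}) we mean a substitution $\Psi\mapsto G\Psi$ with $G\in GL_n(\C(\la))$. This includes the Schlesinger transformations of \cite{jm} and, in matrix form, the confluent transformations of \cite{hh}. The system is \emph{irreducible} if no such substitution makes it block triangular.

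The JMU equations are the compatibility conditions of (\ref{system}) with $\dd\Psi=\Omega\Psi$, where $\dd$ is the differential in the times and the matrix one-form $\Omega$ is rational in $\la$ with poles in $S$. A solution is called \emph{algebraic} if $A$ is an algebraic function of the times, after conjugation by a matrix that depends on the times only. The conjugation allows for the transcendental gauge factors that are already present in the Lax pairs of the Painlev\'e equations.

An \emph{algebraic family} consists of a smooth irreducible variety $T$, an \'etale map $T\to\cT$, and a flat algebraic connection
$$\nabla=\dd_{U\times T}-A\,\dd\la-\Omega$$
on $U\times T$, whose $\la$-equation at $t\in T$ is a system of the above type with the times given by $t$. We regard elements of $\cQ$ as constant vector fields on $T$, and we freely replace $T$ by a dense Zariski open subset or a finite cover. The monodromy data are constant in a family, so irreducibility of the $\la$-equation does not depend on $t$.

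\begin{lemma}\label{family}
An algebraic solution of the JMU equations gives an algebraic family.
\end{lemma}
\begin{proof}
We may suppose that $A$ is algebraic. The form $\Omega$ solves $\dd A=\partial_\la\Omega+[\Omega,A]$. Once its pole orders are bounded, this is a finite linear system with coefficients algebraic in $t$, so it has an algebraic solution.

Since the exponents are distinct, a horizontal endomorphism of (\ref{system}) acts on the formal solution (\ref{formal}) by a constant diagonal matrix. Hence the system splits canonically into summands that have only scalar endomorphisms and no maps between them, and the deformation preserves each summand. On each one we add a scalar form to $\Omega$, so that $\tr\Omega$ is the differential of the sum of the exponents of that summand. The curvature $\dd\Omega-\Omega\wedge\Omega$ is then a horizontal endomorphism that is trace-free on each summand, so it vanishes.
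\end{proof}

\section{Seed solutions}\label{seeds}

There are two ways to write down algebraic families. For the first, let $\la(z)$ be a rational function of degree $n$, with $\la(\infty)=\infty$, all of whose critical values are regular singular points in $S$. Let $\varphi(z)$ be a rational function whose only poles lie above the $a_\nu$ and have order at most $r_\nu$. Choose constants $\vartheta_p$, and put
\begin{equation}\label{expseed}
\psi(z)=e^{\varphi(z)}\prod_{p}(z-p)^{\vartheta_p},\qquad
\Psi=\Big(z_j^{\,i-1}\psi(z_j)\Big)_{i,j=1,\ldots,n}.
\end{equation}
The product is over the finite points above $S$, and $z_1,\ldots,z_n$ are the roots of $\la(z)=\la$. This matrix solves a system (\ref{system}), which we call an \emph{exponential seed}. Its exponents are the polar parts of $\varphi$. So $\varphi$ can be taken to depend linearly on the times, and we obtain an algebraic family.

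The second construction requires $n=2$ and $R=3$. Let $g(\la)$ be a polynomial of degree two that does not vanish at $a_2,\ldots,a_N$, and let $\psi(\la)$ be an exponential seed of size one. Put
\begin{equation}\label{airyseed}
\kappa=\prod_{\nu\geq2}(\la-a_\nu)^{2r_\nu/3},\qquad \xi=\frac{g}{\kappa},\qquad
\Psi=\psi\begin{pmatrix}\Ai(\xi)&\Bi(\xi)\\ \kappa^{-1}\Ai'(\xi)&\kappa^{-1}\Bi'(\xi)\end{pmatrix}.
\end{equation}
Since $\kappa^3$ is a polynomial, the derivatives of $\Psi$ with respect to $\la$ and the coefficients of $g$ are rational multiples of $\Psi$. We call this an \emph{Airy seed}. The difference of its exponents is the polar part of $\tfrac43\xi^{3/2}$. A variation $\delta g$ that fixes these polar parts must vanish at the poles to total order three, as a section of $\mathcal O(2)$, so it is zero. Thus $g$ and $\psi$ give local coordinates on $\cT$, and again we have an algebraic family.

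\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|c|c|}
\hline
Poles & Poincar\'e ranks & $\xi$ & Special polynomials\\ \hline
$\infty$ & $3$ & $g$ & Yablonskii--Vorob'ev\\
$\infty,\,0$ & $1,\,2$ & $g/\la^{4/3}$ & Ohyama (for even $g$)\\
$\infty,\,0,\,1$ & $1,\,1,\,1$ & $g/(\la(\la-1))^{2/3}$ & \\ \hline
\end{tabular}
\caption{The three types of Airy seed.}\label{airytable}
\end{table}

Up to a M\"obius transformation there are three types, shown in Table \ref{airytable}. The first is the seed for Painlev\'e II. Putting $\mu=\la^2$ in (\ref{hhseed}) gives $\xi=9^{1/3}(\tfrac14+\zeta^2\la^2)/\la^{4/3}$, so the algebraic solutions of Painlev\'e III ($D_7$) come from the second. The last two types are among the three solutions in Theorem \ref{dlthm}; the remaining one has $R=2$.

We can now state our main result.

\begin{theorem}\label{main}
Let $n$ be arbitrary and $R\geq3$. In an algebraic family whose $\la$-equation is irreducible, for generic $t$ this equation is a Darboux transform of an exponential seed, or else $n=2$, $R=3$ and it is a Darboux transform of an Airy seed. Conversely, every seed belongs to an algebraic family.
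\end{theorem}

\begin{remark}\label{converse}
Suppose that, as in \cite{jmu}, the residues at the regular singular points are non-resonant. Then the solution of the JMU equations through any Darboux transform of a seed is algebraic. Indeed, it has the same monodromy data as the family of seeds, so the two differ by a matrix $G(\la,t)$. The exponents of formal monodromy and the eigenvalues of the residues determine $G$, up to a left factor independent of $\la$, through finitely many linear conditions at $S$ with coefficients algebraic in $t$. Solving these conditions leads to determinantal formulae \cite{jm}, of which the Wronskians in \cite{hh} are an example.
\end{remark}

A connected cover of $\PP^1$ with at most one branch point is trivial, so the theorem has the following consequence.

\begin{corollary}
Suppose that there is at most one regular singular point. Then the JMU equations have no irreducible algebraic solutions when $n\geq3$ and $R\geq3$, or when $n=2$ and $R\geq4$.
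\end{corollary}

\section{Harmonic metrics and the spectral curve}\label{spectral}

Given a Hermitian metric $H$ on a flat bundle, write $\nabla=\nabla^H+\theta+\theta^\dagger$, where $\nabla^H=\partial_H+\bar\partial_H$ is unitary, $\theta$ is an endomorphism-valued $(1,0)$-form, and $\dagger$ is the adjoint. The metric is \emph{pluriharmonic} if $(\bar\partial_H+\theta)^2=0$. In that case $\theta$ is holomorphic with respect to $\bar\partial_H$, its components commute, and $\partial_H\theta=0$ \cite{simpson}. The restriction of $H$ to any complex curve is again pluriharmonic.

We need the following theorem. It extends results of Sabbah and of Biquard and Boalch \cite{bb} for curves.

\begin{theorem}[Mochizuki {\cite[\S16.2]{mochi}}]\label{mthm}
A semisimple algebraic flat connection on a smooth quasi-projective variety has a pluriharmonic metric which, on a suitable normal crossing compactification, is good wild and adapted to the Deligne--Malgrange filtration.
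\end{theorem}

From now on we fix an algebraic family with irreducible $\la$-equation, and apply this theorem on $U\times T$. After shrinking $T$, its conclusion includes the following properties, which are all that we use.
\begin{itemize}
\item[(H1)] The characteristic polynomial of $\theta$ has algebraic coefficients.
\item[(H2)] Near $\la=a_\nu$, the eigenvalues of $-2\theta$ are the one-forms $\dd_{U\times T}\,q_{\nu,j}$, up to terms whose coefficients with respect to $\dd x/x$ and the differentials of the times are bounded. At a regular singular point the same holds with $q=0$.
\item[(H3)] In an algebraic frame, $H$ and $H^{-1}$ have at most polynomial growth as $\la$ approaches $S$.
\end{itemize}

We also use two standard facts about pluriharmonic metrics on a curve, where $\theta=\Phi\,\dd s$. The first is Simpson's estimate (see \cite[\S2]{simpson} and \cite[\S2]{mochi2}). If the eigenvalues of $\Phi$ have modulus at most $M$ on a disc, then at its centre
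\begin{equation}\label{simpsonest}
|\Phi|_H\leq c\,(1+M),
\end{equation}
where $c$ depends only on $n$ and the radius. The second follows from the fact that $\nabla^H$ has curvature $-[\theta,\theta^\dagger]$. If $\pi$ is a $\bar\partial_H$-holomorphic endomorphism commuting with $\Phi$, then
\begin{equation}\label{bochner}
\partial_s\partial_{\bar s}|\pi|_H^2=|\nabla^H_s\pi|_H^2+\big|[\Phi^\dagger,\pi]\big|_H^2 .
\end{equation}

By (H2), the eigenvalues of $\theta(\partial_\la)$ are distinct near $\la=\infty$. Hence near a generic point we have
$$-2\theta=\sum_{j=1}^n\omega_j\pi_j,$$
with holomorphic one-forms $\omega_j$ and projectors $\pi_j$ of rank one. Each $\omega_j=-2\tr(\theta\pi_j)$ is closed, because $\partial_H\theta=0$ and $\pi_k(\partial_H\pi_j)\pi_k=0$ for all $k$.

For fixed $t$, let $\Sigma=\Sigma_t$ be the compact Riemann surface of the algebraic function $y=\omega(\partial_\la)$. It has $n$ sheets over $\PP^1$, may be disconnected, and is unramified above each $a_\nu$. We call its points above $U$ \emph{interior}, and use a prime for $\dd/\dd\la$. Each $v\in\cQ$ gives another meromorphic function on $\Sigma$, namely $f_v=\omega(v)$. Both $y$ and $f_v$ are finite at interior points. By (H2), the only poles of $f_v$ lie above the $a_\nu$, and its polar parts there are given by $v$. The fact that $\omega$ is closed says that, at fixed $\la$,
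\begin{equation}\label{whitham}
\partial_vy=f_v'.
\end{equation}

Two distinct interior points above the same $\la$ are said to be \emph{joined} if $y$ and all the $f_v$ take the same values at both. Let $Z_t\subset U$ be the finite set over which there is a ramification point or a pair of joined points. Equivalently, $Z_t$ is the set where $\theta$ has fewer than $n$ distinct eigenvalues, as a one-form on $U\times T$. Outside this set all the $\pi_j$ are locally holomorphic.

By (H1), we can shrink $T$ so that the following holds locally on $T$. The set $Z_t$ consists of distinct points $b_1(t),\ldots,b_m(t)$, given by a holomorphic map of constant rank. Near $b_k$, the coefficients of the $\omega_j$ are holomorphic in $t$ and a root of $\la-b_k(t)$. Finally, the same pairs of points are joined for all $t$.

Let $\Gamma$ be the graph whose vertices are the components of $\Sigma$ and the classes of mutually joined points. Each point of a class gives an edge from that class to the component on which it lies.

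\begin{lemma}\label{forest}
For every component $C$ of $\Sigma$ there is a $v$ such that $f_v$ has degree one on $C$ and is constant on each of the other components. In particular, every component has genus zero. Moreover, $\Gamma$ has no cycles.
\end{lemma}
\begin{proof}
Take $v$ to be a simple pole at one point of $C$ above $\infty$. This gives the first two claims. A cycle in $\Gamma$ enters and leaves some component $C$ at two different points, which are also connected through the other components. The function $f_v$ is constant on those components and agrees at joined points. So it takes the same value at two points of $C$, which is impossible.
\end{proof}

It follows that $v\mapsto f_v$ identifies $\cQ$ with the space of functions on $\Sigma$ whose poles are bounded by the pull-back of $D=\sum r_\nu a_\nu$, modulo locally constant functions. We call such a function $f$ \emph{admissible} if $f'$ is finite at all interior points and takes equal values at joined points. Let $V_t\subset\cQ$ be the subspace of those $v$ for which $f_v$ is admissible.

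\begin{lemma}\label{lines}
If $v\in V_t$, then along the line $t+sv$ the set $Z$ is constant, and the eigenvalues of $-2\theta(\partial_\la)$ are the branches of $y+sf_v'$, where $y$ and $f_v$ are taken at $s=0$.
\end{lemma}
\begin{proof}
We first show that $V_t$ is the common kernel of the differentials $\dd b_k$. Near a point $p$ above $b=b_k(t)$, expand $y$ in powers of a root of $\la-b(t)$. Then (\ref{whitham}) becomes
\begin{equation}\label{hodograph}
f_v'=-(\partial_vb)\,y'+\tilde y,
\end{equation}
where $\tilde y$ is holomorphic at $p$ and $\tilde y(p)=\partial_v(y(p))$. The value $\tilde y(p)$ is the same at joined points. So $f_v$ is admissible whenever all the $\partial_vb_k$ vanish.

Conversely, suppose that $f_v$ is admissible. If there is a ramification point $p$ above $b$, let $f_0$ be the function given by Lemma \ref{forest} for its component. Then $f_0'$ has a pole at $p$, so $y'$ does too, by (\ref{hodograph}) for $f_0$. Hence $\partial_vb=0$. Otherwise there are unramified joined points $p,\tilde p$ above $b$, and they lie on different components. With $f_0$ chosen for the component of $p$, we have $f_0'(p)\neq0=f_0'(\tilde p)$. By (\ref{hodograph}) this gives $y'(p)\neq y'(\tilde p)$, and again $\partial_vb=0$.

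Thus $V_t$ is the tangent space to the local fibre of the map $(b_1,\ldots,b_m)$. Along this fibre the branch points are fixed, so the cover $\Sigma\to\PP^1$ and its joined points do not change. Therefore the subspace $V_t\subset\cQ$ does not change, and the fibre is an open piece of an affine subspace. The function $f_v'$ does not change either, since it is determined by the cover and by $v$. Integrating (\ref{whitham}) gives the result for small $s$, and it extends by analytic continuation.
\end{proof}

\section{Proof of main theorem}\label{proof}

Fix $t\in T$ and a small disc $\Delta\subset U\setminus Z_t$, and label the sheets of $\Sigma$ above $\Delta$ by $1,\ldots,n$. For two different sheets, consider the space of functions on $\Delta$ given by
$$W_{ij}=\{\,f_i'-f_j' : f\ \text{admissible}\,\}.$$
The proof has two parts. We show that the projectors are horizontal when these spaces are large enough, and then that they nearly always are.

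\begin{proposition}\label{flat}
Let $B$ be a set of sheets such that $\dim W_{ij}\geq2$ whenever $i\in B$ and $j\notin B$. Then on $\Delta\times\{t\}$ the projector $\pi_B=\sum_{i\in B}\pi_i$ is self-adjoint, and is horizontal for the $\la$-equation.
\end{proposition}
\begin{proof}
We may assume that $B$ is a non-empty proper subset. Throughout, $i\in B$ and $j\notin B$. Since $\dim W_{ij}\geq2$, a generic $v\in V_t$ has the property that, with $f=f_v$, the functions $f_i'-f_j'$ and $y_i-y_j$ are linearly independent for all such pairs.

Let $L$ be the component through $t$ of the preimage in $T$ of the line $t+\C v$. This is a compact Riemann surface with finitely many points removed, and $s$ is a local coordinate on it. At each missing point, $s$ tends to a limit $s_*\in\PP^1$. By Lemma \ref{lines}, the set $Z$ is constant along $L$, and the eigenvalues of $-2\theta(\partial_\la)$ on $\Delta\times L$ are $y_k+sf_k'$ for $k=1,\ldots,n$.

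By linear independence, every $\la_0\in\Delta$ outside a discrete set satisfies
\begin{equation}\label{separate}
f_i\neq f_j,\qquad f_i'\neq f_j',\qquad y_i+s_*f_i'\neq y_j+s_*f_j'
\end{equation}
for all pairs $i,j$ and all of the finitely many finite limits $s_*$. Fix such a $\la_0$. On the curve $\{\la_0\}\times L$, the spectral projector of $\theta(\partial_\la)$ onto the eigenvalues labelled by $B$ is single-valued, and is defined outside a finite set. It extends holomorphically across that set, because the curve does not meet $Z$. We continue to call it $\pi_B$.

We claim that $|\pi_B|_H$ is bounded on this curve. Near a missing point with $s_*$ finite, the eigenvalues of $\theta(\partial_\la)$ are uniformly bounded on a fixed disc about $\la_0$. Applying (\ref{simpsonest}) on this disc, separately for each point of $L$, shows that $|\theta(\partial_\la)|_H$ is bounded at $\la_0$. By (\ref{separate}), the eigenvalues labelled by $B$ stay away from the others. Now $\pi_B$ is a contour integral of the resolvent, and an $n\times n$ matrix satisfies $|X^{-1}|\leq c_n|X|^{n-1}/|\det X|$. Hence $\pi_B$ is bounded near this point. If $s_*=\infty$, then (\ref{simpsonest}) gives $|\theta(\partial_\la)|_H=O(|s|)$, and the same argument applies to $-2\theta(\partial_\la)/s$, whose eigenvalues tend to the $f_k'(\la_0)$. This proves the claim.

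By (\ref{bochner}), the function $|\pi_B|_H^2$ is subharmonic on $\{\la_0\}\times L$. It is bounded, so it extends to the compact surface and is constant. Using (\ref{bochner}) again, $\pi_B$ commutes with $\theta(v)^\dagger$, so $\pi_B^\dagger$ commutes with $\theta(v)$. At the point $(\la_0,t)$, the first condition in (\ref{separate}) shows that $\pi_B$ is a polynomial in $\theta(v)$. It therefore commutes with $\pi_B^\dagger$, and a normal idempotent is self-adjoint.

By continuity, $\pi_B$ is self-adjoint on all of $\Delta\times\{t\}$. Being also holomorphic, it is parallel for $\nabla^H$ there. It commutes with $\theta$, and hence with $\theta^\dagger$. So it is parallel for $\nabla$.
\end{proof}

The hypothesis on $R$ enters only through the next lemma.

\begin{lemma}\label{count}
Let $R\geq3$. Then $\dim W_{ij}\geq2$, except possibly when $R=3$ and $i,j$ are the two sheets of a component of degree two.
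\end{lemma}
\begin{proof}
Let $\mathcal G$ be the space of functions on $\PP^1$ with poles bounded by $D$. It contains $\la$, and the derivatives of its elements form a space of dimension $R$.

Suppose first that the sheets $i,j$ lie on different components $C,\tilde C$. If these are connected in $\Gamma$, delete the first edge of the path from $C$ to $\tilde C$; this edge is a point above some $b\in Z_t$. By Lemma \ref{forest}, $C$ and $\tilde C$ are now disconnected. Put $f=g(\la)$ with $g\in\mathcal G$ on all the components still connected to $C$, and $f=0$ on the rest. This function is admissible, provided that $g'(b)=0$ if an edge was deleted. Since $f_i'-f_j'=g'$, we get $\dim W_{ij}\geq R-1\geq2$.

Now suppose that both sheets lie on one component $C$, of degree $d$. Let $\mathcal O(C)$ be the space of functions on $C$ with poles bounded by the pull-back of $D$, which has dimension $Rd+1$. If $f\in\mathcal O(C)$ and $f'$ is finite at interior points, then $f$ extends to an admissible function on $\Sigma$. Indeed, on the part of $\Gamma$ attached to $C$ at a point $p$ we take $f'(p)\la$, and on the other connected pieces of $\Gamma$ we take zero. So we need only work on $C$.

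The rational functions on $C$ with $f_i=f_j$ form a proper subfield containing $\C(\la)$. This gives a factorization $C\to C_0\to\PP^1$, where $C_0$ has genus zero and its degree $d_0$ is a proper divisor of $d$. Note that $f_i'=f_j'$ implies $f_i=f_j$. For if $f_j=f_i+c$, then an element of the monodromy group taking sheet $i$ to sheet $j$ adds $c$ to $f_i$, and this element has finite order.

Let $J(C)$ be the space of holomorphic differentials near the interior ramification points, modulo holomorphic multiples of $\dd\la$. Its dimension is the total ramification $\rho$ at interior points, and $f'$ is finite at these points exactly when $\dd f$ vanishes in $J(C)$. Define $\mathcal O(C_0)$, $J(C_0)$ and $\rho_0$ in the same way. Pull-back and trace split the map $\dd:\mathcal O(C)\to J(C)$ into the corresponding map for $C_0$ and a complementary map
$$\mathcal O^0\longrightarrow J^0,\qquad \dim\mathcal O^0=R(d-d_0),\qquad \dim J^0=\rho-\rho_0.$$
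By the previous paragraph, the kernel of the latter map injects into $W_{ij}$. The Riemann--Hurwitz formula gives $\rho=2d-2-\sigma$ and $\rho_0=2d_0-2-\sigma_0$, where $\sigma\geq\sigma_0$ are the total ramifications above $S$. Therefore
$$\dim W_{ij}\geq R(d-d_0)-(\rho-\rho_0)\geq(R-2)(d-d_0).$$
This is at least two unless $R=3$ and $d-d_0=1$. In the latter case $d=2$, since $d_0$ divides $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The converse was shown in section \ref{seeds}. For the direct statement, let $M$ be the differential module over $\C(\la)$ defined by the $\la$-equation at $t$. The two results above apply on every small disc in $U\setminus Z_t$. A horizontal projector on a punctured disc extends across the puncture if $\nabla$ is nonsingular there, so the projectors that they provide extend across $Z_t$. Being self-adjoint, these projectors have norm one, and by (H3) their entries have polynomial growth at $S$.

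Suppose that $R=3$ and that $\Sigma$ has a component of degree two. Proposition \ref{flat} applies to the set $B$ of its two sheets. The projector $\pi_B$ is single-valued, so it is rational, and it is a non-zero horizontal idempotent of $M$. Irreducibility gives $n=2$. This case is dealt with in the appendix.

In every other case, Proposition \ref{flat} applies to each sheet separately, so all the $\pi_j$ are horizontal. They then have no local monodromy about $Z_t$, which means that $\Sigma$ is unramified over $U$. For a meromorphic function $F$ on $\Sigma$, the endomorphism $\sum_jF_j\pi_j$ is single-valued and meromorphic on $U$, and has polynomial growth at $S$. So it is rational. This defines an action of the ring $\C(\Sigma)$ on $M$, and the Leibniz rule holds for it because the $\pi_j$ are horizontal.

Since $M$ is irreducible, $\Sigma$ is connected, and by Lemma \ref{forest} we have $\C(\Sigma)=\C(z)$. Thus $M$ is a differential module of dimension one over $\C(z)$, with singularities only above $S$ and with the exponents $q_{\nu,j}$. The solution of such a module is a function $\psi(z)$ as in (\ref{expseed}). The map $\la(z)$ is ramified only above the regular singular points. Hence $M$ is the module of an exponential seed.
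\end{proof}

\section{Reducible systems and the Fourier transform}\label{reducible}

For most types of pole, the assumption of irreducibility can be removed.

\begin{proposition}\label{split}
Let $R\geq3$. In any algebraic family, for generic $t$ every composition factor of the $\la$-equation is a Darboux transform of a seed. If some $r_\nu\geq2$, then the $\la$-equation is the direct sum of its composition factors.
\end{proposition}
\begin{proof}
Let $M$ be the $\la$-equation over the algebraic closure of $\C(T)$, and let $M'$ be a submodule. Differentiation in a time direction induces a horizontal linear map $M'\to M/M'$. This map is zero, since the two modules have no exponent in common at $\infty$. So every subquotient of $M$ inherits a flat deformation in its own times, and Theorem \ref{main} applies to the composition factors.

Now take $r_1\geq2$, and suppose that $M$ is not semisimple. Then it has a subquotient that is a non-split extension of an irreducible module by another one. Starting from a generic point, where these modules are $M_1$ and $M_2$, vary the times by adding $x\la$ to the exponents of $M_2$ at $\infty$. By constancy of the monodromy data, the two modules become $M_1$ and $M_2\otimes e^{x\la}$, up to twists by rank one connections in $x$. Put $K=\operatorname{Hom}(M_1,M_2)$. The extension class spans a line in
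$$H^1_{\mathrm{dR}}\big(U,K\otimes e^{x\la}\big)$$
which is algebraic in $x$ and invariant under the Gauss--Manin connection.

This connection is the Fourier transform of the module $\Gamma(U,K)$ over the Weyl algebra; we refer to \cite{malgrange} for the standard facts that follow. Every exponent of $K$ at $a_\nu$ has degree exactly $r_\nu$. Since $r_1>1$, the transform has no singularities at finite $x$. So our line is single-valued, and hence rational in $x$. It therefore comes from a non-zero submodule of $\Gamma(U,K)$ whose transform has generic rank one.

On the other hand, any non-zero submodule of $\Gamma(U,K)$ is torsion-free over $\C[\la]$, of some generic rank $k\geq1$. By the index formula, its transform has generic rank at least
$$k(r_1-1)+k\sum_{\nu\geq2}r_\nu=k(R-1)\geq2.$$
This is a contradiction.
\end{proof}

Together with Lemma \ref{family} and Remark \ref{converse}, this gives a complete answer for these systems.

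\begin{corollary}
Suppose that $R\geq3$, that some pole has Poincar\'e rank at least two, and that the regular singular points are non-resonant. Then a solution of the JMU equations is algebraic if and only if its linear system is a Darboux transform of a direct sum of exponential seeds and Airy seeds. Airy seeds occur only when $R=3$.
\end{corollary}

\section{Conclusions}

When $R\geq3$, enlarging the matrices produces no new exceptional algebraic solutions of the JMU equations. Apart from the exponential seeds, there are only the three families in Table \ref{airytable}. In this sense the Airy seeds behind the Yablonskii--Vorob'ev and Ohyama polynomials are sporadic, and are not the first members of a series.

The bound on $R$ cannot be lowered. For $R=2$, the parabolic cylinder equation is rigid, so it lies in an algebraic family, but for generic order it is neither of our two kinds of seed. For $R=1$, the $3\times3$ equations already include Painlev\'e VI \cite{harnad}, with all the exceptional solutions in \cite{lt}. We have not classified the solutions with $R\leq2$. Two further questions are left open. One is whether non-split extensions can occur when $R\geq3$ and every $r_\nu$ equals one. The other is the classification for ramified or repeated exponents. The construction in section \ref{spectral} seems well suited to ramified exponents, but it makes essential use of the fact that they are distinct.

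\section*{Appendix: Systems of size two}
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{equation}{0}

Here we complete the proof of Theorem \ref{main} when $n=2$ and $R=3$. The argument is that of Diarra and Loray \cite{dl}, adapted to the case where the poles are held fixed.

We use Theorem E of \cite{lpt}. For an irregular flat meromorphic $\mathfrak{sl}_2$-connection on a projective manifold, it gives two possibilities, up to projective birational equivalence. Either the connection becomes diagonal on a generically finite cover, or it is the pull-back, by a rational map $w$, of a connection on a curve. (The unipotent case in that theorem is regular.) We apply this to the trace-free part of $\nabla$ on a compactification of $U\times T$.

In the first case there are exactly two algebraic invariant lines, distinguished by their exponents. By irreducibility, they define a connected double cover $Y$ of $\PP^1$. It is unramified over $U$ and over the $a_\nu$, so it does not depend on $t$. The connection is the direct image of a rank one connection on an open subset of $Y\times T$. Applying Theorem \ref{mthm} to the latter gives a function of degree one on $Y$, just as in Lemma \ref{forest}. So we have an exponential seed.

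In the second case, for generic $t$ the map $w$ has some degree $d\geq1$ in $\la$, so the base curve is $\PP^1$. Suppose that the projective connection on the base has $N_0$ irregular points, whose slopes lie in $\frac12\mathbb Z$ and add up to $\tau$. Suppose also that its other non-removable singular points have projective monodromy of orders $m_l\in\{2,3,\ldots,\infty\}$. Slopes are multiplied by ramification indices, so $d\tau=R=3$.

For $v\in\cQ$, the derivative $\partial_vw$ is a section of $w^*T\PP^1$, which has degree $2d$. Consider a point of multiplicity $e$ above a singular point of the base. If it belongs to $S$, then it does not move, and $\partial_vw$ vanishes there to order at least $e$. Otherwise the singularity must be removed by the pull-back. It is then a regular one with $m_l$ dividing $e$, and $\partial_vw$ vanishes to order at least $e-1\geq e(1-1/m_l)$. The sections $\partial_vw$ span a space of dimension at least three, because $w$ determines the differences of the exponents. Hence
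\begin{equation}\label{rh}
3\leq 2d+1-dN_0-d\sum_l\Big(1-\frac1{m_l}\Big),\qquad\text{that is,}\qquad
\frac{2\tau}{3}+N_0+\sum_l\Big(1-\frac1{m_l}\Big)\leq2 .
\end{equation}

It follows that $N_0=1$, and that there are three cases. In each of them the monodromy relation determines the Stokes data, and so determines the connection on the base \cite{dl}.
\begin{itemize}
\item If $\tau=3/2$, there is no other singular point, and the base is the Airy equation. Here $d=2$. As the Poincar\'e ranks are integers, $w$ has a single double pole, so it is a quadratic polynomial.
\item If $\tau=1$, there is no other singular point and the base is diagonal. This belongs to the first possibility above.
\item If $\tau=1/2$, the base is Bessel's equation in the variable $\sqrt w$, with a regular singular point of order $m\in\{2,3\}$ at $w=0$. For $m=2$ it is dihedral, which again belongs to the first possibility. For $m=3$ it is equivalent to the Bessel equation of order $1/3$. Then $d=6$ and equality holds in (\ref{rh}), so every zero of $w$ is triple. Thus $w$ is a constant multiple of $\xi^3$, with $\xi$ as in (\ref{airyseed}).
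\end{itemize}
Bessel functions of order $1/3$ are Airy functions up to a scalar factor. So in both of the remaining cases the $\la$-equation is projectively equivalent to the one solved by $\Ai(\xi)$ and $\Bi(\xi)$. The two differ by a twist of rank one with singularities in $S$, which is the factor $\psi$ in (\ref{airyseed}). This completes the proof.

\end{document}
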